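# Exact fluctuation exponents for last passage percolation with heavy-tailed weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider planar last passage percolation with weight tail $t^{-\alpha}$, $2<\alpha<5$. A prediction of Zhang and Krug says that passage times fluctuate on scale $n^{3/(2\alpha-1)}$ and geodesics wander on scale $n^{(1+\alpha)/(2\alpha-1)}$. We prove both statements, up to constant factors, for Poisson last passage percolation with $2<\alpha<7/2$. We also obtain the corresponding exponents in every dimension and an exact one-big-jump formula for the upper tail. On the lattice we obtain the same exponents under the usual curvature hypothesis, and upper bounds without it.

## 1. Introduction

### The models

Fix $d\ge1$ and put $D=d+1$. In the *Poisson model*, $\mathbb X=\mathbb R^D$ and the *sites* are the points of a unit-rate Poisson process. In the *lattice model*, $\mathbb X=\mathbb Z^D$ and every point is a site. Sites carry i.i.d. weights $X_y\ge0$ with tail $\bar F(t)=P(X>t)$. Write $\mathbb X_+$ for the nonnegative orthant.

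A *chain* is a set of sites that is totally ordered coordinatewise. Its weight is $S(\gamma)=\sum_{y\in\gamma}X_y$. For $u\le v$, let $L(u,v)$ be the largest weight of a chain in $(u,v]:=[u,v]\setminus\{u\}$, and put $L(x)=L(0,x)$. A maximizing chain is a *geodesic*. On the lattice we take geodesics to be full nearest-neighbour paths.

The tail assumptions are
$$\text{(T+)}\quad \bar F(t)\le Ct^{-\alpha}\ \ (t>0),\qquad\qquad \text{(T−)}\quad \bar F(t)\ge ct^{-\alpha}\ \ (t\ge1).$$
Put
$$\chi=\frac{d+2}{2\alpha-d},\qquad \xi=\frac{1+\chi}{2}=\frac{1+\alpha}{2\alpha-d},\qquad \beta=\alpha-\frac d2 .$$

Under (T+) with $\alpha>D$, the shape function $g(x)=\lim_n n^{-1}EL(\lfloor nx\rfloor)$ is finite, homogeneous, concave and continuous on $\mathbb R_+^D$ [M, CP, BSV]. In the Poisson model the law of $L(x)$ depends only on the volume of $[0,x]$, so $g(x)=\mu(x_1\cdots x_D)^{1/D}$ with $0<\mu<\infty$.

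### The problem and previous results

Zhang [Z] and Krug [K] predicted that sufficiently heavy tails with $\alpha>D$ give fluctuation exponent $\chi$ and wandering exponent $\xi$. For $d=1$ the predicted range is $2<\alpha<5$. The prediction is supported by simulations [BBP, GLBR]. The closest rigorous results are the following.

- For $d=1$ and $\alpha<2$, Hambly and Martin [HM] found the scaling limit. There the largest weights determine the leading order.
- For $\alpha=D$, Ganguly, Ginsburg and Nam [GGN] proved superlinear growth and concentration.
- Baslingker, Spivak and Virág [BSV] determined the order of the mean at $\alpha=D$ and the exact condition for $g<\infty$.
- Dey and Zygouras [DZ] treated heavy-tailed polymers whose temperature diverges with their length.

These results do not give the exponents for any $\alpha>D$. Of the range $2<\alpha<5$, [GGN] say that "a rigorous analysis of any LPP model in this regime remains wide open."

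### Results

Throughout we assume (T+) and
$$d+1<\alpha<2+\tfrac32d,\qquad\text{equivalently}\qquad \tfrac12<\chi<1.\tag{1}$$
In the plane this is $2<\alpha<7/2$.

Let $\tau(x)=\sum_i x_i$ and $\Sigma=\{y\in\mathbb R_+^D:\tau(y)=1\}$. Call $\mathbf e\in\Sigma$ *regular* if its coordinates are positive and there are a linear function $h$ and constants $\kappa,\kappa'>0$ such that, for all $y\in\Sigma$,
$$\text{(C+)}\quad g(y)\le h(y)-\kappa|y-\mathbf e|^2,\qquad \text{(C−)}\quad g(y)\ge h(y)-\kappa'|y-\mathbf e|^2 .$$
By concavity and boundedness it suffices to check these near $\mathbf e$. The formula for $g$ shows that **every interior direction of the Poisson model is regular**.

If $\tau(y)$ is an integer, let $[y]\in\mathbb Z^D$ be obtained by rounding each coordinate up or down while preserving $\tau$. Put $x_n=n\mathbf e$ in the Poisson model and $x_n=[n\mathbf e]$ on the lattice. Write $y^\perp=y-\tau(y)\mathbf e$. The *width* of a chain is $\max_{y\in\gamma}|y^\perp|$.

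**Theorem 1.** *Assume also (T−), and let $\mathbf e$ be regular. In either model, the following hold for large $n$.*

*(a) $E|L(x_n)-EL(x_n)|\asymp n^\chi$ and $g(x_n)-EL(x_n)\asymp n^\chi$.*

*(b) $P(L(x_n)>g(x_n)+rn^\chi)\asymp r^{-\beta}$, uniformly for $1\le r\le n^{1-\chi}$.*

*(c) For $r\ge1$ and $0<\varepsilon<1$,*
$$P(\text{some geodesic to }x_n\text{ has width}>rn^\xi)\le Cr^{-2},$$
$$\limsup_{n\to\infty}P(\text{some geodesic to }x_n\text{ has width}\le\varepsilon n^\xi)\le C\varepsilon^c .$$

If $\beta>2$, which holds when $d\ge2$ or $\alpha>5/2$, the proof also gives $\operatorname{Var}L(x_n)\asymp n^{2\chi}$. If $\beta\le2$, part (b) shows that the variance is of larger order.

**Theorem 2 (one big jump).** *In the Poisson model, let $\mathbf e$ be interior and suppose $t^\alpha\bar F(t)$ has a positive limit. Put*
$$I_n(w)=\int_{[0,x_n]}\bar F\big(w+g(x_n)-g(y)-g(x_n-y)\big)\,dy .$$
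*If $w_n/n^\chi\to\infty$, then*
$$\sup_{w\ge w_n}\left|\frac{P(L(x_n)>g(x_n)+w)}{I_n(w)}-1\right|\longrightarrow0 .$$

**Theorem 3 (lattice, no curvature hypothesis).** *In the lattice model, for $f\in\mathbb R^D$ let*
$$G_n(f)=\max_{z\in\mathbb X_+,\ \tau(z)=n}\big(L(z)+f\cdot z\big),\qquad \Gamma(f)=\max_{y\in\Sigma}\big(g(y)+f\cdot y\big),$$
*and let $z_n$ attain $G_n(f)$. For Lebesgue-almost every $f$,*
$$E|G_n(f)-n\Gamma(f)|\le n^{\chi+o(1)},\qquad E|z_n-n\nabla\Gamma(f)|^2\le n^{2\xi+o(1)}.$$

We do not settle the planar prediction for $7/2\le\alpha<5$, where $\chi\le1/2$. Nor do we prove that the lattice model has a regular direction.

### Method

Cline and Hsing [CH] prove uniform one-big-jump asymptotics for i.i.d. sums. They truncate, apply the exponential Markov inequality with a parameter tuned to the deviation, and split the exponential moment at the reciprocal of that parameter. Below the split a second-moment estimate applies, and above it the summands are rare. A Bonferroni inequality gives the lower bound.

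We apply this scheme to a maximum over chains, at every dyadic truncation level. The second-moment estimate now requires a bound on the number of large weights that a geodesic collects. That number is controlled by exponential moments at lower truncation levels. The two bounds form an induction that closes with no loss in the constants (Proposition 5).

## 2. Notation and tools

Put $\rho=1/\chi=2\beta/(d+2)$, so that $1<\rho<2$ and $\rho<\beta$. We may assume $\kappa\le1$. Constants $c,C$ may depend on the model and on $\mathbf e,h,\kappa,\kappa'$. The measure $dy$ is Lebesgue or counting measure. Expected sums over sites are computed by the Mecke formula or, on the lattice, by independence.

For $x\in\mathbb X_+$ define
$$q(x)=h(x)-\kappa\frac{|x^\perp|^2}{\tau(x)},\qquad \Delta(x)=h(x)-EL(x),$$
with $q(0)=0$. We have $L(u,w)\ge L(u,v)+L(v,w)$, with independent summands. Hence $\Delta$ is subadditive, (C+) gives $EL\le g\le q$, and
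$$\kappa|x^\perp|^2/\tau(x)\le\Delta(x)\le C\tau(x).\tag{2}$$

For an integer $i\ge0$ put
$$S_i(\gamma)=\sum_{y\in\gamma}(X_y\wedge2^i),\qquad N_i(\gamma)=\#\{y\in\gamma:X_y>2^i\}.$$
Then $0\le S_{i+1}-S_i\le2^iN_i$. Let $L_i$ be the passage time defined by $S_i$, and put $\Delta_i=h-EL_i$. A superscript $\circ$ on a passage time means that both endpoints are excluded.

We use three standard inequalities.

1. *Entropy inequality* [BLM, §4.9]. If $Q$ has relative entropy $H$ with respect to $P$, then $E_QU\le H+\log Ee^U$.

2. *Modified log-Sobolev inequality* [BLM, Theorem 6.6]. Let $Z$ be a function of finitely many independent variables, and let $Z_k\le Z$ not depend on the $k$th one. For $\lambda>0$, the measure $dQ=e^{\lambda Z}dP/Ee^{\lambda Z}$ has relative entropy at most $\frac{\lambda^2}{2}E_Q\sum_k(Z-Z_k)^2$.

3. *Von Bahr–Esseen inequality* [BE]. For independent centred variables and $1\le p\le2$, $E|\sum Z_k|^p\le2\sum E|Z_k|^p$.

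Sections 3 and 4 use only (T+), (1) and (C+). There $\mathbf e$ may lie on the boundary of $\Sigma$.

## 3. Exponential moments for truncated weights

Put $\lambda_i=2^{-i}/B$, where $B\ge2$ will be chosen in Proposition 5. Until then, constants do not depend on $B$. Consider the statement
$$\log E\,e^{\lambda_i(L_i(y)-q(y))}\le\tau(y)2^{-\rho i}\quad\text{for all }y\in\mathbb X_+ .\tag{$H_i$}$$
By Jensen's inequality, $(H_i)$ implies the same bound with any $\lambda\in(0,\lambda_i]$ in place of $\lambda_i$.

Fix $x\in\mathbb X_+\setminus\{0\}$ and write $\hat y=y-\tau(y)x/\tau(x)$. For a chain $\gamma$ in $(0,x]$, let $y_1<\dots<y_k$ be its sites of weight greater than $2^i$. Put $y_0=0$, $z_m=y_m-y_{m-1}$, and
$$\mathcal E_i(\gamma)=\sum_{m=1}^k|\hat z_m|^2/\tau(z_m).$$
By Cauchy–Schwarz,
$$\mathcal E_i(\gamma)\ge|\hat y_m|^2/\tau(x)\quad\text{for every }m.\tag{3}$$

The next expansion is related to the entropy-controlled estimates of [BT] and the insertion estimate of [BSV]. Here the quadratic cost comes from the passage times of the smaller weights.

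**Lemma 4.** *There is $c_0>0$ with the following property. Suppose $(H_i)$ holds, $0<\lambda\le\lambda_i$, $\theta\ge0$, $a>0$, and*
$$e^\theta\,2^{-\alpha i}\lambda^{-d/2}a^{-1-d/2}\le c_0 .\tag{4}$$
*Then*
$$E\max_\gamma\exp\Big\{\lambda\big(S_i(\gamma)-q(x)+\tfrac\kappa2\mathcal E_i(\gamma)\big)+\theta N_i(\gamma)\Big\}\le2e^{\tau(x)(2^{-\rho i}+a)} .$$

*Proof.* With $y_1,\dots,y_k$ as above,
$$S_i(\gamma)\le k2^i+\sum_{m=1}^kL_i^\circ(y_{m-1},y_m)+L_i(y_k,x).$$
For fixed $y_1,\dots,y_k$, these passage times are independent of each other and of the weights $X_{y_m}$. Put $z_{k+1}=x-y_k$. Expanding the squares, and omitting $z_{k+1}$ if it is zero, gives
$$\sum_{m=1}^{k+1}q(z_m)=q(x)-\kappa\sum_{m=1}^{k+1}\frac{|\hat z_m|^2}{\tau(z_m)}\le q(x)-\kappa\mathcal E_i(\gamma).$$

Bound the maximum by the sum over $k$ and $y_1<\dots<y_k$. Use $(H_i)$, the bound $\lambda2^i\le1$, and the inequality $1\le e^{a\tau(x)}\prod_{m\le k}e^{-a\tau(z_m)}$. The expectation is then at most
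$$e^{\tau(x)(2^{-\rho i}+a)}\sum_{k\ge0}\big(e^{\theta+1}\bar F(2^i)\,I\big)^k,\qquad I=\int_{\mathbb X_+\setminus\{0\}}\exp\Big\{-a\tau(z)-\frac{\lambda\kappa|\hat z|^2}{2\tau(z)}\Big\}dz .$$
The Gaussian factor integrates to at most $C(t/\lambda)^{d/2}$ over the hyperplane $\tau=t$. This also holds on the lattice, since there $t/\lambda\ge1$. Hence $I\le C\lambda^{-d/2}a^{-1-d/2}$. For small $c_0$ the geometric series has ratio at most $1/2$. ∎

For $b\ge B$ define
$$U_{i,b}(x)=\max_\gamma\big(S_i(\gamma)+b2^iN_i(\gamma)\big)-q(x).$$
Under $(H_i)$ we have
$$\log E\exp\frac{U_{i,b}(x)}{b2^i}\le Cb\,\tau(x)2^{-\rho i}.\tag{5}$$
Indeed, Lemma 4 with $\lambda=1/(b2^i)$, $\theta=1$ and $a=Cb2^{-\rho i}$ gives (5) with an extra term $\log2$. The variable $U_{i,b}(Nx)$ dominates a sum of $N$ independent copies of $U_{i,b}(x)$. Applying the bound at $Nx$, dividing by $N$ and letting $N\to\infty$ removes the extra term.

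**Proposition 5.** *If $B$ is large enough, then $(H_j)$ holds for every $j\ge0$. For such a fixed $B$, all $j\ge0$ and all $x\in\mathbb X_+$,*
$$\log E\,e^{\lambda_j(L_j(x)-h(x))}\le\tau(x)2^{-\rho j}-\tfrac12\lambda_j\Delta(x),\tag{6}$$
$$\operatorname{Var}L_j(x)\le\lambda_j^{-2}\big(\tau(x)2^{-\rho j}+\lambda_j\Delta_j(x)\big),\tag{7}$$
$$\Delta_j(x)\le2\Delta(x)+C\tau(x)2^{(1-\rho)j}.\tag{8}$$

*Proof.* Assume $(H_i)$ for all $0\le i<j$. Fix $x\ne0$ and put
$$\tau=\tau(x),\qquad \delta=q(x)-EL_j(x)\ge0,\qquad u=\tau2^{-\rho j}+\lambda_j\delta .$$
For $0<\lambda\le\lambda_j$, let $\psi(\lambda)=\log Ee^{\lambda(L_j(x)-q(x))}$, and let $Q$ be $P$ tilted by $e^{\lambda L_j(x)}$. Its relative entropy is $H=\lambda\psi'-\psi$. Convexity of $\psi$ gives $E_QL_j(x)\ge EL_j(x)$.

Let $\gamma$ attain $L_j(x)$. Put
$$n_i=E_QN_i(\gamma),\qquad Y=\max_{0\le i<j}2^{-\rho(j-i)}n_i,$$
with $Y=0$ if $j=0$. These quantities are finite.

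*Step 1: entropy controls the counts.* We have
$$S_i(\gamma)\ge L_j(x)-\sum_{l=i}^{j-1}2^lN_l(\gamma).$$
Apply the entropy inequality to $\lambda_iU_{i,B}(x)$ and use (5). This gives
$$n_i\le H+CB\tau2^{-\rho i}+\lambda_i\delta+\frac1B\sum_{l=i}^{j-1}2^{l-i}n_l .$$
Multiply by $2^{-\rho(j-i)}$. Since $\rho>1$, we get $Y\le H+CBu+CY/B$. For large $B$,
$$Y\le2H+CBu.\tag{9}$$

*Step 2: the counts control entropy.* We claim that
$$H\le\frac{\lambda^2}2E_Q\sum_{y\in\gamma}(X_y\wedge2^j)^2.\tag{10}$$
On the lattice, setting $X_y$ to zero lowers $L_j(x)$ by at most $(X_y\wedge2^j)1_{\{y\in\gamma\}}$. So (10) follows from the modified log-Sobolev inequality. In the Poisson model, partition $[0,x]$ into small cells, apply the same inequality by emptying one cell at a time, and let the mesh tend to zero. Dominated convergence applies because the number of sites in $[0,x]$ has all exponential moments.

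Let $N_*$ be the largest cardinality of a chain in $(0,x]$. Then $Ee^{N_*}\le e^{2\tau}$. On the lattice this is clear. In the Poisson model, with $V=\operatorname{vol}[0,x]\le(\tau/D)^D$, counting subchains gives
$$Ee^{N_*}\le\sum_k\frac{((e-1)V)^k}{(k!)^D}\le\exp\big\{D((e-1)V)^{1/D}\big\}\le e^{2\tau}.$$
Thus $E_QN_*\le H+2\tau$.

Next, $(X\wedge2^j)^2\le1+3\sum_{i<j}4^i1_{\{X>2^i\}}$. Since $\rho<2$, we have $\sum_{i<j}4^in_i\le C4^jY$ and $4^{-j}\tau\le u$. Inserting these bounds and (9) into (10) gives
$$H\le\frac C{B^2}\Big(\frac\lambda{\lambda_j}\Big)^2(H+Bu).$$
Fix $B$ large, independently of $j$, $x$ and $\lambda$. Then
$$H\le\tfrac12(\lambda/\lambda_j)^2u .$$

*Step 3: integration.* We have $(\psi/\lambda)'=H/\lambda^2$, and $\psi(\lambda)/\lambda\to-\delta$ as $\lambda\to0$. Therefore
$$\psi(\lambda_j)\le-\lambda_j\delta+\tfrac12u=\tfrac12\tau2^{-\rho j}-\tfrac12\lambda_j\delta .$$
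This proves $(H_j)$ and completes the induction. It also proves (6), because $h-q+\delta/2\ge\Delta_j/2\ge\Delta/2$. Since $H/\lambda^2\to\frac12\operatorname{Var}L_j(x)$ as $\lambda\to0$, and $\delta\le\Delta_j(x)$, we obtain (7).

*Step 4: the cost of truncation.* Put $\eta=(\rho-1)/2$. For $i\ge j$, let $\theta_i=(1-2^{-\eta})2^{-\eta(i-j)}$ and $b_i=B/\theta_i$. The $\theta_i$ sum to one, so every chain satisfies
$$\sum_{i\ge j}\theta_i(S_i+b_i2^iN_i)\ge S_j+2(S-S_j).$$
Evaluate this on a geodesic for $L(x)$. By (5) and Jensen's inequality,
$$2EL(x)-EL_j(x)-q(x)\le\sum_{i\ge j}\theta_iEU_{i,b_i}(x)\le CB^2\tau\sum_{i\ge j}\theta_i^{-1}2^{(1-\rho)i}\le C'\tau2^{(1-\rho)j}.$$
Since $q\le h$, this implies (8). ∎

From now on $B$ is fixed and constants may depend on it.

## 4. The upper tail

**Proposition 6.** *For every $K\ge2\beta$ there are $\varepsilon,C>0$ with the following property. Let $T\ge1$, $x\in\mathbb X_+$, $0<\tau(x)\le T$, and $w=rT^\chi$ with $r\ge1$. Call a site $y\in(0,x]$ large if*
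$$X_y>\varepsilon\big(w+|\hat y|^2/T\big).$$
*Then*
$$P\big(\text{some chain in }(0,x]\text{ with no large site has }S>q(x)+w\big)\le Cr^{-K}.\tag{11}$$
*Consequently,*
$$P(L(x)>q(x)+w)\le Cr^{-\beta}.\tag{12}$$

*Proof.* We may assume that $r$ exceeds a large constant. Put $A=4K/\kappa$ and $\varepsilon=1/(2A)$. Let
$$R_w(\gamma)=\max\{|\hat y|^2/T:\ y\in\gamma,\ X_y>\varepsilon w/2\},$$
with $\max\emptyset=0$. Let $\mathcal A(w)$ be the event that some chain has all weights at most $\varepsilon w$ and satisfies
$$S(\gamma)-q(x)+\tfrac\kappa2R_w(\gamma)\ge\tfrac\kappa4w .$$

Choose $i$ with $A\log r\le\lambda_iw<2A\log r$. For large $r$ we have $T^\chi\le2^i\le\varepsilon w/2$. A chain as above then satisfies $S\le S_i+\varepsilon wN_i$, and $R_w\le\mathcal E_i$ by (3).

Apply Lemma 4 with $\lambda=\lambda_i$, $a=1/T$ and $\theta=\lambda_i\varepsilon w\le\log r$. Since $\chi\beta=1+d/2$, the left side of (4) is at most $Cr^{1-\beta}(\log r)^\beta$. This is small because $\beta>1$. Markov's inequality gives
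$$P(\mathcal A(w))\le2e^2e^{-\lambda_i\kappa w/4}\le2e^2r^{-K}.$$

Now take a chain as in (11). Let $k\ge0$ be the least integer such that all its weights are at most $\varepsilon2^kw$. If $k=0$, then $\mathcal A(w)$ occurs. If $k\ge1$, its heaviest site $y$ has $X_y>\varepsilon2^{k-1}w$. As $y$ is not large, $|\hat y|^2/T>(2^{k-1}-1)w$, so $\mathcal A(2^kw)$ occurs. Summing over $k$ proves (11).

The expected number of large sites is at most
$$C\int_{y\in\mathbb X_+,\ \tau(y)\le T}\big(w+|\hat y|^2/T\big)^{-\alpha}dy\le CT(Tw)^{d/2}w^{-\alpha}=Cr^{-\beta}.\tag{13}$$
This proves (12). ∎

## 5. The mean passage time

In Sections 5–7, $\mathbf e$ is regular. Put $C_0=\sqrt D$, so that $|[y]-y|\le C_0$. Identify the hyperplane $\{\tau=0\}$ isometrically with $\mathbb R^d$. Define
$$\mathcal W=\{x\in\mathbb X_+:\tau(x)\ge1,\ |x^\perp|\le\tau(x)^\xi\}.$$
Since $\mathbf e$ is interior and $\xi<1$, every $x\in\mathbb X$ with $\tau(x)$ large and $|x^\perp|\le\tau(x)^\xi$ lies in $\mathbb X_+$.

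We use the following form of the stepping-back device (see, for example, [GH]). Suppose $a\le u\le u'\le a'$, and let $\mathcal F$ be the environment in the slab $\{\tau(u)<\tau\le\tau(u')\}$. Apply superadditivity and integrate out the environment outside the slab. This gives
$$L(u,u')-h(u'-u)\le E\big[L(a,a')-h(a'-a)\mid\mathcal F\big]+\Delta(u-a)+\Delta(a'-u').\tag{14}$$
The inequality holds for every slab configuration. It therefore holds simultaneously for all admissible $u,u'$ on the two boundary hyperplanes. It also holds with $L_j,\Delta_j$ in place of $L,\Delta$.

The next proof follows the outline of Alexander's method [A]: find efficient increments, then assemble them. Using (14) avoids the usual logarithmic loss.

**Proposition 7.** *For $x\in\mathbb X_+$ with $\tau(x)\ge1$,*
$$\Delta(x)\le C\big(\tau(x)^\chi+|x^\perp|^2/\tau(x)\big).$$

*Proof.* We first show that $\Delta/\tau^\chi$ is bounded on $\mathcal W$. Suppose it is not. By (2) it is bounded on bounded subsets of $\mathcal W$. Hence there are arbitrarily large $M$ and points $x\in\mathcal W$ such that, with $T=\tau(x)$,
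$$\Delta(x)\ge0.9MT^\chi,\qquad \Delta(y)\le M\tau(y)^\chi\quad\text{for }y\in\mathcal W,\ \tau(y)\le T.\tag{15}$$
By (2), $T\ge cM^{1/(1-\chi)}$. Put
$$k=\lceil(\log M)^2\rceil,\quad t=\Big\lfloor\frac T{2k}\Big\rfloor,\quad s=\lfloor tM^{-1/\chi}\rfloor,\quad b=\frac{s^\xi}{2\sqrt d},\quad v=\frac{x^\perp}{kt}.$$
Because $\chi>1/2$, we have $s\to\infty$ as $M\to\infty$. Also $s/t\to0$ and $|v|\le3t^{\xi-1}$. Choose $j$ with $2^j\le t^\chi<2^{j+1}$, and write $\lambda=\lambda_j\asymp t^{-\chi}$. Constants below do not depend on $M$.

*Step 1: passage between cubes.* Partition $\mathbb R^d$ into the cubes $b(m+[0,1)^d)$, $m\in\mathbb Z^d$. Let $Y_l(m,m')$ be the supremum of $L_j(u,u')-h(u'-u)$ over $u\le u'$ in $\mathbb X$ such that $\tau(u)=lt$, $\tau(u')=(l+1)t$, and $u^\perp,u'^\perp$ lie in the cubes $m,m'$ respectively. Define
$$\Theta(m)=\inf\{\Delta(y):y\in\mathbb X_+,\ \tau(y)=t+2s,\ |y^\perp-bm|\le2C_0\}.$$
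Here $\sup\emptyset=-\infty$ and $\inf\emptyset=\infty$.

Apply (14) for $L_j$ with
$$a=[(lt-s)\mathbf e+bm],\qquad a'=[((l+1)t+s)\mathbf e+bm'].$$
Both $u-a$ and $a'-u'$ lie in $\mathcal W$ and have $\tau=s$. By (8) and (15), $\Delta_j$ is at most $2Ms^\chi+Cst^{\chi-1}\le Ct^\chi$ at each of them. The conditional Jensen inequality and (6) now give
$$Ee^{\lambda Y_l(m,m')}\le\exp\{C-\tfrac12\lambda\Theta(m'-m)\}.\tag{16}$$
By (2), $\Theta(m)\ge cb^2|m|^2/t$. Since $2\xi=1+\chi$,
$$\sum_me^{-\lambda\Theta(m)/4}\le C(t/s)^{d\xi}\le M^C.\tag{17}$$

*Step 2: efficient increments.* Let $p_N=[Nt(\mathbf e+v)]$. By the definition of $g$ and (C−),
$$\limsup_N\Delta(p_N)/N\le\kappa't|v|^2\le Ct^\chi .$$
Thus (8) gives $\lambda\Delta_j(p_N)\le CN$ for large $N$.

Every chain in $(0,p_N]$ lies on a monotone path from $0$ to $p_N$, polygonal or nearest-neighbour according to the model. Cutting this path at the hyperplanes $\tau=lt$ gives
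$$L_j(p_N)-h(p_N)\le\max_{(m_l)}\sum_{l=0}^{N-1}Y_l(m_l,m_{l+1}),$$
where $m_0=0$ and $m_N$ is the cube containing $p_N^\perp$. Different slabs are independent. Jensen's inequality, (16) and (17) therefore give
$$e^{-CN}\le e^{CN}M^{CN}\exp\Big\{-\frac\lambda4\inf_{(m_l)}\sum_l\Theta(m_{l+1}-m_l)\Big\}.$$
Choose a nearly minimizing sequence, and near-minimizers in the definition of $\Theta$. For large $N$ this produces $y_1,\dots,y_N\in\mathbb X_+$ with $\tau(y_l)=t+2s$ and
$$\frac1N\sum_l\Delta(y_l)\le Ct^\chi\log M,\qquad\Big|\frac1N\sum_ly_l^\perp-tv\Big|\le3C_0 .$$
By (2), we also have $N^{-1}\sum_l|y_l^\perp|^2\le Ct^{1+\chi}\log M$.

*Step 3: assembly.* Let $z$ be the sum of $k$ independent uniform samples from $y_1,\dots,y_N$. Subadditivity and a variance calculation give, as $M\to\infty$,
$$E\Delta(z)\le Ck^{1-\chi}(\log M)T^\chi=o(MT^\chi),$$
$$E|z^\perp-x^\perp|^2\le Ck^{-\chi}(\log M)T^{2\xi}+Ck^2=o(T^{2\xi}).$$
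By Markov's inequality, some realization satisfies both bounds up to a factor $3$. Since $\tau(x-z)=(\frac12+o(1))T$, this realization has $x-z\in\mathcal W$. Hence
$$\Delta(x)\le\Delta(z)+\Delta(x-z)\le(2^{-\chi}+o(1))MT^\chi .$$
This contradicts (15), because $2^{-\chi}<0.9$.

*Step 4: general $x$.* Put $T=\tau(x)$, $r=\max(1,|x^\perp|^2/T^{2\xi})$ and $k=\lceil(4r)^{1/(1-\chi)}\rceil$. Then $|x^\perp|/k\le\frac12(T/k)^\xi$. If $T/k$ exceeds a large constant, write $x$ as a sum of $k$ points of $\mathbb X_+$, each within $C_0$ of $x/k$. These points lie in $\mathcal W$, so
$$\Delta(x)\le Ck(T/k)^\chi\le CrT^\chi .$$
If $T/k$ is bounded, the same estimate follows from (2). ∎

We record two consequences. First, $E|L-h|=\Delta+2E(L-h)^+$. So Proposition 7 and (12) give
$$E|L(x)-h(x)|\le C\big(\tau(x)^\chi+|x^\perp|^2/\tau(x)\big)\qquad(\tau(x)\ge1).\tag{18}$$
Second, fix $p$ with $\rho<p\le2$ and $p<\beta$, taking $p=2$ if $\beta>2$. Then
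$$\|L(x)-h(x)\|_p\le C\tau(x)^\chi\qquad(x\in\mathcal W).\tag{19}$$
For the positive part, use (12). The negative part is at most $|L_j(x)-h(x)|$. If $2^j\asymp\tau(x)^\chi$, its $L^2$ norm is at most $C\tau(x)^\chi$ by (7), (8) and Proposition 7.

## 6. Proof of Theorem 1

### A single large weight

Let $R\subset(0,x]$, let $\phi$ be a positive function on $R$, and put $m=\int_R\bar F(\phi(y))dy$. Let $E_y$ be events determined by the environment off $y$. Then
$$P\big(\text{some site }y\in R\text{ has }X_y>\phi(y)\text{ and }E_y\text{ occurs}\big)\ge\int_R\bar F(\phi(y))\big(P(E_y)-m\big)dy.\tag{20}$$
To see this, require in addition that no other site $y'\in R$ has $X_{y'}>\phi(y')$. This makes the events disjoint, and it costs at most $m$ in conditional probability.

**Lemma 8.** *Let $x\in\mathcal W$ with $T=\tau(x)$ large, and let $1\le r\le T^{1-\chi}$. Then*
$$P(L(x)>h(x)+rT^\chi)\ge cr^{-\beta}.$$

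*Proof.* Put $w=rT^\chi\le T$ and
$$R=\{y\in\mathbb X:T/3\le\tau(y)\le2T/3,\ |y^\perp|\le c_1\sqrt{Tw}\}.$$
For small $c_1$, this set lies in $(0,x]$ and has measure of order $T(Tw)^{d/2}$. By (18), Markov's inequality and $EX<\infty$, there is $C_1$ such that
$$E_y=\{L^\circ(0,y)+L(y,x)\ge h(x)-C_1w\}$$
has probability at least $1/2$ for every $y\in R$.

Take $\phi=Aw$. Then $m\asymp A^{-\alpha}r^{-\beta}$. Fix $A\ge C_1+1$ so large that $m\le1/4$. By (20), the probability in the lemma is at least $m/4$. ∎

### Parts (a) and (b)

We have $0\le h(x_n)-g(x_n)\le C/n$. Part (b) therefore follows from (12) and Lemma 8. Since $EL\le h$, Lemma 8 also gives $E|L(x_n)-EL(x_n)|\ge cn^\chi$. Both upper bounds in (a) follow from (19), as does the variance bound when $\beta>2$.

It remains to prove
$$\Delta(y)\ge c\,\tau(y)^\chi\quad\text{when }|y^\perp|\le2C_0\text{ and }\tau(y)\text{ is large}.\tag{21}$$
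We compare with an independent sum, in the spirit of [ADH]. Put $T=\tau(y)$ and $Z_l=L((l-1)y,ly)$. For fixed $k$,
$$(L(ky)-h(ky))^+\le\Big(L(ky)-\sum_{l\le k}Z_l\Big)+\Big|\sum_{l\le k}(Z_l-EZ_l)\Big| .$$
The first term on the right has mean at most $k\Delta(y)$. For large $T$ we have $ky\in\mathcal W$. Lemma 8, (19) and the von Bahr–Esseen inequality give
$$c\,k^\chi T^\chi\le k\Delta(y)+Ck^{1/p}T^\chi .$$
Since $1/p<\chi$, a large fixed $k$ proves (21).

### Part (c), upper bound

Let $V$ be the maximum of
$$L(z)-h(z)+\frac{\kappa|z^\perp|^2}{8n}$$
over $z=0$ and all sites $z\ge0$ with $\tau(z)\le n$. We claim that
$$P(V>rn^\chi)\le C/r\qquad(r\ge1).\tag{22}$$
We may assume $r$ is large. On the event in (22), choose a site $z$ with least $\tau(z)$ at which the expression exceeds $rn^\chi$, breaking ties lexicographically. Then $\tau(z)$ is a stopping time for the environment revealed by increasing $\tau$. The environment above that level is therefore independent of the past and has its original law.

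Put $b=n^\xi/(2\sqrt d)$ and $a_m=[2n\mathbf e+bm]$ for $m\in\mathbb Z^d$. Choose $m$ with $|a_m^\perp-z^\perp|\le n^\xi$. Then $a_m-z\in\mathcal W$. By (18), with conditional probability at least $1/2$,
$$L(z,a_m)\ge h(a_m-z)-Cn^\chi .$$
Since $|z^\perp|^2\le2|a_m^\perp|^2+2n^{2\xi}$, in that case
$$L(a_m)-q(a_m)\ge(r-C)n^\chi+\frac{\kappa|a_m^\perp|^2}{4n}>\big(r/2+c|m|^2\big)n^\chi .$$
Apply (12) to those $a_m$ that lie in $\mathbb X_+$. We obtain
$$P(V>rn^\chi)\le C\sum_m(r+|m|^2)^{-\beta}\le Cr^{d-\alpha}\le C/r,$$
which proves (22).

Let $V'$ be the maximum of $0$ and the values $L^\circ(z,x_n)-h(x_n-z)$ at sites $z\in(0,x_n]$. By reflection, $V'$ also satisfies (22). For any site $z$ on any geodesic, $L(x_n)=L(z)+L(z,x_n)$. Hence
$$\frac{\kappa|z^\perp|^2}{8n}\le V+V'+X_{x_n}+|L(x_n)-h(x_n)|,$$
where $X_{x_n}$ is omitted in the Poisson model. By (22) and (18), the right side exceeds $\kappa r^2n^\chi/8$ with probability at most $Cr^{-2}$. This is the first assertion of (c).

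### Part (c), lower bound

We may assume $\varepsilon$ is small and $n$ is large depending on $\varepsilon$. Put $s=\lceil(2\varepsilon)^{1/\xi}n\rceil$, $t=As$ and $N=\lfloor n/t\rfloor$, where $A$ is a large integer to be chosen. Choose integers $0=t_0<\dots<t_N=n$ with gaps in $[t,2t]$. Put $a_l=[(t_l-s)\mathbf e]$, $a_l'=[(t_{l+1}+s)\mathbf e]$, and
$$Z_l=E\big[L(a_l,a_l')-h(a_l'-a_l)\ \big|\ \text{environment in }\{t_l<\tau\le t_{l+1}\}\big].$$
The $Z_l$ are independent. By (21) and (19), $EZ_l\le-c_2t^\chi$ and $\|Z_l\|_p\le Ct^\chi$, with constants independent of $A$ and $\varepsilon$.

Suppose a geodesic has width at most $\varepsilon n^\xi$. Its interpolating path crosses each level $t_l$ at a point $u_l$ with $|u_l^\perp|\le\varepsilon n^\xi$. Then $u_l-a_l$ and $a_l'-u_{l+1}$ lie in $\mathcal W$. By (14) and Proposition 7,
$$L(x_n)-h(x_n)\le\sum_{l<N}(Z_l+Cs^\chi).$$
Fix $A$ so that $Cs^\chi\le c_2t^\chi/2$. At least one of the following must then occur:
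$$\sum_{l<N}(Z_l-EZ_l)\ge\tfrac14c_2Nt^\chi,\qquad L(x_n)-h(x_n)\le-\tfrac14c_2Nt^\chi .$$
By the von Bahr–Esseen inequality and (18), their probabilities sum to at most $CN^{1-p}+CN^{\chi-1}$. Since $N\ge c\varepsilon^{-1/\xi}$, Theorem 1 follows. ∎

## 7. Proof of Theorem 2

Put $x=x_n$ and $w=rn^\chi$. Here $q(x)=h(x)=g(x)$ and $\hat y=y^\perp$. For $y\in[0,x]$ define
$$J(y)=g(x)-g(y)-g(x-y),\qquad Z_y=L^\circ(0,y)+L(y,x)-g(y)-g(x-y).$$
The variable $L(y)$ has the law of $L(n'\mathbf e)$ for a real $n'\le n$ with $g(n'\mathbf e)=g(y)$. The same applies to $x-y$. Thus (18) gives $E|Z_y|\le Cn^\chi$ uniformly in $y$, the case $n'<1$ being trivial. For fixed $\eta\in(0,1)$,
$$P(|Z_y|>\eta w)\le C/(\eta r).$$

By (C+), $J(y)\ge\kappa|y^\perp|^2/n$. By (C−), $J(y)\le C|y^\perp|^2/n$ when $n/3\le\tau(y)\le2n/3$. It follows that
$$I_n(w)\asymp n\,\min(n,\sqrt{nw})^d\,w^{-\alpha},\qquad\text{so}\qquad cr^{-\alpha}\le I_n(w)\le Cr^{-\beta}.$$
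Use Proposition 6 with $T=n$ and $K=2\beta>\alpha$. The same integration shows that the expected number of large sites in $[0,x]$ is at most $CI_n(w)$.

Outside the event in (11), the inequality $L(x)>g(x)+w$ requires a large site $y$ with $X_y+Z_y>w+J(y)$. Split according to whether $Z_y\le\eta w$. The Mecke formula gives
$$P(L(x)>g(x)+w)\le I_n((1-\eta)w)+\frac C{\eta r}I_n(w)+Cr^{-2\beta}.$$
Conversely, apply (20) with $\phi(y)=(1+\eta)w+J(y)$ and $E_y=\{Z_y\ge-\eta w\}$. This gives
$$P(L(x)>g(x)+w)\ge I_n((1+\eta)w)\Big(1-\frac C{\eta r}-Cr^{-\beta}\Big).$$
Since $J\ge0$ and $t^\alpha\bar F(t)$ converges to a positive limit, uniformly for $w\ge w_n$ we have
$$\frac{I_n((1-\eta)w)}{I_n(w)}\le(1-\eta)^{-\alpha}+o(1),\qquad\frac{I_n((1+\eta)w)}{I_n(w)}\ge(1+\eta)^{-\alpha}-o(1).$$
Let $n\to\infty$, so that $r\to\infty$ uniformly, and then let $\eta\to0$. ∎

## 8. Proof of Theorem 3

*Condition (C+) holds for almost every $f$.* The function $\Gamma$ is convex and Lipschitz. By Alexandrov's theorem it has a second-order expansion at almost every $f$. Fix such an $f$. Then $\mathbf e=\nabla\Gamma(f)$ is the maximizer in the definition of $\Gamma(f)$, and for some $C>0$,
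$$\Gamma(f+u)\le\Gamma(f)+\mathbf e\cdot u+C|u|^2\quad\text{for all }u .$$
Put $h(y)=\Gamma(f)\tau(y)-f\cdot y$, so that $h(\mathbf e)=g(\mathbf e)$. For $y\in\Sigma$,
$$g(y)\le\Gamma(f+u)-(f+u)\cdot y\le h(y)-u\cdot(y-\mathbf e)+C|u|^2 .$$
Minimizing over $u$ gives (C+). Hence Sections 3 and 4 apply.

With maxima over $z\in\mathbb X_+$ such that $\tau(z)=n$, put
$$G=G_n(f)-n\Gamma(f)=\max_z\big(L(z)-h(z)\big),\qquad V_*=\max_z\Big(L(z)-h(z)+\frac{\kappa|z^\perp|^2}{2n}\Big).$$

*Upper bound on $V_*$.* Let $w=rn^\chi$ with $r\ge1$. If $V_*>w$, then $L(z)>q(z)+w_z$ for some $z$, where $w_z=w+\kappa|z^\perp|^2/(2n)$. Apply Proposition 6 to each pair $(z,w_z)$ with $T=n$.

Since $|y^\perp|\le|\hat y|+|z^\perp|$, a site that is large for any of these pairs satisfies $X_y>c\varepsilon(w+|y^\perp|^2/n)$. As in (13), such a site exists with probability at most $C_Kr^{-\beta}$. There are at most $Cn^d$ endpoints, so (11) gives
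$$P(V_*>rn^\chi)\le C_K(r^{-\beta}+n^dr^{-K}).$$
Integrating gives $EV_*^+\le C_Kn^{\chi+d/K}$. Since $K$ is arbitrary, $EV_*^+\le n^{\chi+o(1)}$.

*Lower bound on $EG$.* Choose $j$ with $2^j\asymp n^\chi$. Put $\Delta_*=\min_{\tau(z)=n}\Delta(z)$ and $p_N=[Nn\mathbf e]$. Since $h(\mathbf e)=g(\mathbf e)$, we have $\Delta(p_N)=o(N)$ as $N\to\infty$. By (8), $\lambda_j\Delta_j(p_N)\le CN$ for large $N$.

Cut paths to $p_N$ at the levels $n,2n,\dots$. Jensen's inequality, independence and (6) give
$$e^{-CN}\le\Big(\sum_{\tau(z)=n}Ee^{\lambda_j(L_j(z)-h(z))}\Big)^N\le\big(Cn^de^{-\lambda_j\Delta_*/2}\big)^N .$$
Hence $EG\ge-\Delta_*\ge-Cn^\chi\log n$.

Finally, $G\le V_*$ and $\kappa|z_n-n\mathbf e|^2/(2n)\le V_*-G$. Therefore
$$E|G|\le2EV_*^+-EG\le n^{\chi+o(1)},\qquad E|z_n-n\mathbf e|^2\le n^{1+\chi+o(1)}=n^{2\xi+o(1)}.\qquad∎$$
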